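# A proof of Soare's low₂ conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the lattice of computably enumerable supersets of any coinfinite low₂ computably enumerable set is isomorphic to the lattice of all computably enumerable sets. Modulo finite sets the isomorphism is $\Delta^0_3$, which is optimal. It follows that a c.e. degree is low₂ exactly when all its coinfinite c.e. sets have this lattice of supersets.

## 1. Introduction

Let $\mathcal E$ be the lattice of computably enumerable (c.e.) sets, and let $\mathcal L(A)$ be the lattice of c.e. supersets of a c.e. set $A$. A star denotes the quotient by the finite sets. The set $A$ is *low₂* if $A''\equiv_T\emptyset''$.

The lattice $\mathcal L^*(A)$ is a basic invariant of the orbit of $A$. Cholak and Harrington [4] showed that any automorphism of $\mathcal E$ can be made $\Delta^0_3$ inside $A$ without changing its action on $\mathcal L^*(A)$. They also characterized orbits by isomorphisms of superset lattices that respect certain splits. Their theorems take the isomorphism of superset lattices as given. The best-known problem about constructing such isomorphisms is Soare's conjecture that $\mathcal L^*(A)\cong\mathcal E^*$ for every coinfinite low₂ c.e. set $A$.

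### Previous results

Let $A$ be c.e. and coinfinite.

- Lachlan [8] proved that if $A$ is low₂, then it has a maximal superset. Shoenfield [11] proved that every non-low₂ c.e. degree contains a coinfinite c.e. set with no maximal superset.
- Soare [12] proved $\mathcal L^*(A)\cong\mathcal E^*$ when $A$ is low.
- Maass [9] proved that there is an effective isomorphism exactly when $\overline A$ is semilow$_{1.5}$, that is, when $\{e:W_e\subseteq^*A\}$ is $\Sigma^0_2$.
- Cholak [1] obtained an isomorphism when $\overline A$ is semilow₂ and $A$ has the outer splitting property. Some low₂ sets lack this property, by Downey, Jockusch and Schupp [5].
- Cholak, Downey and Greenberg [3] proved that if $A$ is low₂, then every $\Sigma^0_3$ Boolean algebra is $\mathcal L^*(H)$ for some c.e. $H\supseteq A$. To my knowledge, this was the strongest result on supersets covering all low₂ sets.

The question appears in Soare's book [13]; see also [2]. A solution by Harrington, Lachlan, Maass and Soare was announced in [7], but no proof appeared, and [3] records the problem as open.

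### New results

**Theorem 1.** *Let $A$ be a coinfinite low₂ c.e. set. Then $\mathcal L^*(A)$ and $\mathcal E^*$ are $\Delta^0_3$-isomorphic. Moreover, there is a bijection $\pi:\overline A\to\omega$ such that, for every $X\subseteq\overline A$,*
$$A\cup X\text{ is c.e.}\iff \pi(X)\text{ is c.e.}$$
*In particular, $\mathcal L(A)\cong\mathcal E$.*

Here "$\Delta^0_3$-isomorphic" means that the isomorphism and its inverse are given on indices by $\emptyset''$-computable functions.

**Corollary 2.** *For a c.e. degree $\mathbf d$, the following are equivalent.*

1. *$\mathbf d$ is low₂.*
2. *$\mathcal L^*(A)\cong\mathcal E^*$ for every coinfinite c.e. $A\in\mathbf d$.*
3. *For every coinfinite c.e. $A\in\mathbf d$ and every c.e. $B$, there is a c.e. $C\supseteq A$ with $\mathcal L^*(C)\cong\mathcal L^*(B)$.*

*Proof.* Theorem 1 gives (1)⇒(2). For (2)⇒(3), let $C$ correspond to $B$ under the isomorphism. For (3)⇒(1), take $B$ maximal and apply Shoenfield's theorem. ∎

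Taking $B$ maximal or hyperhypersimple recovers the superset theorems of [8] and [3].

### The method

We use several ideas from the $\Delta^0_3$ automorphism method of Cholak [1] and Harrington and Soare [7]. Numbers travel on a tree. A state that is finite on one side is emptied on the other. An inconsistent guess is excluded by letting it act so as to refute itself. The use of true stages and $\Delta^0_3$ guessing for low₂ sets comes from [8] and [3].

The obstacle is identified in [3]. One must wait before trusting that a number lies outside $A$. During the wait, the opponent can enumerate the number into further sets. So one can split "high" states but not "low" ones.

Our construction never needs to split a low state. We keep a finite set of permitted states, and guarantee a supply of numbers only in states that the opponent cannot raise. Waiting is harmless in those states. If a low state turns out to be finite on one side, its being low gives us a move with which to empty it on the other. The main work is to preserve this weak invariant when a new set is added. We do this with finitely many preliminary steps, called traps.

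Apart from standard facts about the arithmetical hierarchy, the proof uses only the recursion theorem and Martin's domination theorem.

## 2. Conventions and the use of low₂

Fix coinfinite low₂ c.e. sets $A_0,A_1$, with computable enumerations $(A_{j,s})$. We prove $\mathcal L^*(A_0)\cong\mathcal L^*(A_1)$. Theorem 1 is the case $A_1=\emptyset$.

"Almost all" means all but finitely many. We use the convention that $\varphi_{q,s}(x){\downarrow}=y$ implies $y<s$.

We work with two copies of $\omega$, called *side* 0 and *side* 1. Their elements are *balls*. A ball $x$ of side $j$ is a *survivor* if $x\notin A_j$. A stage $s$ is *settled for $x$* if $x$ is a survivor and
$$A_{j,s}\restriction x=A_j\restriction x.$$
This relation is $A_j$-computable. The settled stages of a survivor form a nonempty final segment of $\omega$.

Since $A_j$ is low₂, the oracle $\emptyset''$ uniformly decides $\Pi^0_2(A_j)$ statements. Our only other use of the hypothesis is the following lemma.

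**Lemma 3.** *Let $P_1,\dots,P_r$ be $A_j$-computable sets of pairs $(x,s)$, each with infinitely many first coordinates. There is an index $q$ such that $\varphi_q$ is total and, for each $k$, infinitely many $x$ satisfy*
$$\exists s\,[(x,s)\in P_k\ \text{ and }\ \varphi_{q,s}(x){\uparrow}].$$
*The oracle $\emptyset''$ can find such a $q$ from indices for the $P_k$.*

*Proof.* Let $h(n)$ be the least $t$ such that every $P_k$ contains a pair $(x,s)$ with $n\le x\le t$ and $s\le t$. Then $h\le_T A_j$.

By Martin's theorem [10], a set that computes a function dominating all computable functions is high. A low₂ set is not high. So there is an increasing computable $p$ with $p(n)\ge h(n)$ for infinitely many $n$. For such an $n$, the pairs above satisfy $s\le p(n)\le p(x)$. Hence any index for $p$ works.

The required property of $q$ is $\Pi^0_2(A_j)$, so $\emptyset''$ can search for one. ∎

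## 3. Boards and the tree

### States and boards

A *state* is a finite binary string. Coordinate $2e+j$ *belongs to side $j$*. On side $j$ it records membership in $W_e$. On side $1-j$ it records membership in a set that we build.

For states of equal length, write $\nu\le_j\mu$ if $\mu$ is obtained from $\nu$ by changing some coordinates belonging to side $j$, possibly none, from 0 to 1. Thus, on side $j$, the given enumerations raise states in $\le_j$, and our enumerations raise them in $\le_{1-j}$.

A *board* is a tuple $B=(n,S,D_0,D_1)$ such that:

- $S\subseteq\{0,1\}^n$, and $D_0,D_1$ are disjoint subsets of $S$;
- for each $j$, no member of $D_j$ is $\le_{1-j}$-maximal in $S$.

We call $n$ the *dimension*. The set $S$ consists of the permitted states, and $D_j$ of those we undertake to empty on side $j$. Put
$$H_j(B)=\{\nu\in S\setminus D_j:\nu\text{ is $\le_j$-maximal in }S\}.$$
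These are the states that we keep supplied on side $j$.

A board $B'=(n',S',D'_0,D'_1)$ *refines* $B$ if $n'\in\{n,n+1\}$ and, for all $\eta\in S'$ and both $j$,
$$\eta\restriction n\in S,\qquad\text{and}\qquad \eta\restriction n\in D_j\Rightarrow\eta\in D'_j .$$

Let $n=2e+i$ with $i\in\{0,1\}$. An *instruction over $B$* consists of:

- a board $B'$ refining $B$;
- two *gate indices* $q_0,q_1\in\omega$;
- optionally, a *trap*, which is a pair $(\nu,\nu')$ of states in $S$ with $\nu\le_{1-i}\nu'$, such that $\nu\notin D_i$ if $\nu=\nu'$.

Being an instruction over $B$ is decidable.

### The tree

Each node $\beta$ has a board $B(\beta)$. We write $n(\beta)$, $S(\beta)$, $D_j(\beta)$ and $H_j(\beta)$ accordingly. The root has the board $(0,\{\lambda\},\emptyset,\emptyset)$, where $\lambda$ is the empty string.

The children of $\beta$ are the nodes $\beta^\frown(I,k)$, where $I$ is an instruction over $B(\beta)$ and $k\in\omega$. Such a child has the board, gate indices and trap of $I$. Children are ordered from left to right by the numerical codes of the pairs $(I,k)$. Each node therefore has finitely many siblings to its left.

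If a node $\alpha$ raises the dimension from $2e+i$ to $2e+i+1$, it *introduces* coordinate $2e+i$. It then builds a c.e. set $V_\alpha$ on side $1-i$.

At any moment of stage $s$, the *$\beta$-state* of a ball $x$ of side $j$ is the following string of length $n(\beta)$.

- Coordinate $2e+j$ is 1 iff $x\in W_{e,s}$.
- A coordinate belonging to side $1-j$ is 1 iff $x$ is currently in $V_\gamma$, where $\gamma\subseteq\beta$ introduces that coordinate.

The limit of this string is the *final $\beta$-state* of $x$.

If $n(\beta)=2e+i$, a ball is *$\beta$-marked* at stage $s$ if it is on side $i$ and belongs to $W_{e,s}$. Balls of side $1-i$ are never $\beta$-marked.

The *gate* of a node with gate indices $q_0,q_1$ is *open* for a ball $x$ of side $j$ at stage $s$ if $\varphi_{q_j,s}(x){\downarrow}$. Otherwise it is *closed*.

### True nodes and routes

The construction has a parameter $c$, an index for a partial $\emptyset''$-computable function $f$. The values of $f$ are intended to be instructions. We choose $c$ in Section 6.

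The graph of $f$ is $\Sigma^0_3$. So there are c.e. sets $Q_{m,I,k}$, uniformly in $c,m,I,k$, such that
$$f(m)=I\iff\exists k\ (Q_{m,I,k}\text{ is infinite}).$$

We define a node $\delta_s$ of length $s$, whose initial segments are said to be *visited* at stage $s$. Let $v(\alpha,s)$ be the number of visits to $\alpha$ before stage $s$. Given $\beta=\delta_s\restriction m$ with $m<s$, continue to the leftmost child $\alpha=\beta^\frown(I,k)$ such that $(I,k)$ has code at most $s$ and
$$|Q_{m,I,k,s}|>v(\alpha,s).$$
If there is none, continue to the leftmost child whose code exceeds $s$.

The root is *true*. Suppose that $\beta$ is true, $|\beta|=m$, and $f(m)$ is an instruction over $B(\beta)$. Then the leftmost child $\beta^\frown(I,k)$ with $Q_{m,I,k}$ infinite is also *true*. Its instruction is $f(m)$, and $\emptyset''$ can find it.

For $s\ge x$, the *route* $\rho_s(x)$ is the lexicographically least of the nodes $\delta_t\restriction x$ with $x\le t\le s$. It is eventually constant in $s$, since $\omega^x$ is lexicographically well ordered.

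**Lemma 4.** *A true node $\alpha$ is visited infinitely often, and $\delta_s$ lies to its left only finitely often. For almost all $x$, the route of $x$ is never left of $\alpha$, eventually extends $\alpha$, and extends $\alpha$ forever once it does so.*

*Proof.* Argue by induction, and let $\beta$ be the parent of $\alpha$. A left sibling of $\alpha$ has a finite set $Q$, so the first rule chooses it only finitely often. The second rule chooses it only at stages below its code.

If $\alpha$ were visited only finitely often, it would be eligible under the first rule at every late visit to $\beta$. At each such visit, $\alpha$ or a left sibling would be chosen, which is impossible.

The assertion about routes holds whenever $x\ge|\alpha|$ and $x$ exceeds all stages $s$ at which $\delta_s$ is left of $\alpha$. ∎

## 4. The construction

We attach *records* to balls. There are two kinds for each node $\alpha$ and state $\eta$, called *$(\alpha,\eta)$-claims* and *$(\alpha,\eta)$-entries*. A record is put on a ball $x$ of side $j$ only at a stage $s\ge x$ with $x\notin A_{j,s}$. It is *live* at stage $t\ge s$ if
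$$A_{j,t}\restriction(x+1)=A_{j,s}\restriction(x+1).$$
It is *sound* if $s$ is settled for $x$. The following is immediate.

**(R)** A sound record stays live forever. At a stage settled for $x$, every live record on a ball $y\le x$ of the same side is sound.

At stage $s$, on each side $j$, the balls $x\le s$ outside $A_{j,s}$ take turns in increasing order. All counts below refer to side $j$.

In its turn, $x$ travels down $\rho_s(x)$, beginning by *reaching* the root. Suppose that $x$ has reached $\beta$ in $\beta$-state $\mu$. Step 5 ensures that $\mu\in S(\beta)$. If $\mu\le_{1-j}\mu'\in S(\beta)$, to *move $x$ to $\mu'$* means to enumerate $x$ into those sets $V_\gamma$, $\gamma\subseteq\beta$, that change its $\beta$-state to $\mu'$. Perform the following steps.

1. **Claims.** For each child $\alpha'$ of $\beta$ with $v(\alpha',s)>0$, let $\eta$ be the $\alpha'$-state of $x$. Put an $(\alpha',\eta)$-claim on $x$ if all of the following hold:
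   - $\eta\in H_j(\alpha')$;
   - the gate of $\alpha'$ is closed for $x$;
   - fewer than $v(\alpha',s)$ balls $y<x$ carry a live $(\alpha',\eta)$-claim.

   We say that $\alpha'$ *holds* $x$ if $x$ carries a live $(\alpha',\eta)$-claim, old or new, for its present $\alpha'$-state $\eta$.

2. **Gate.** If $\beta=\rho_s(x)$, then $x$ *stops* at $\beta$. Otherwise let $\alpha$ be the child of $\beta$ on $\rho_s(x)$. If a left sibling of $\alpha$ holds $x$, or the gate of $\alpha$ is closed for $x$, then $x$ stops at $\beta$. If not, $x$ *passes the gate of $\alpha$*.

3. **Trap.** If $\alpha$ has a trap $(\nu,\nu')$, $x$ is $\beta$-marked and $\mu=\nu$, then $x$ is *trapped*. Move it to $\nu'$, which does nothing if $\nu'=\nu$. It stops at $\beta$.

4. **Entry.** This step applies only if $\alpha$ builds a set on side $j$ and $x$ has come to this step for $\alpha$ for the first time. Put $x$ into $V_\alpha$ if $\mu1\in S(\alpha)$ and fewer balls $y<x$ carry a live $(\alpha,\mu1)$-entry than carry a live $(\alpha,\mu0)$-entry. In either case, put an $(\alpha,\eta)$-entry on $x$, where $\eta$ is its resulting $\alpha$-state.

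5. **Test.** If the $\alpha$-state of $x$ is in $S(\alpha)$, then $x$ *reaches* $\alpha$, and we repeat these steps there. Otherwise $x$ stops at $\beta$.

Stopping ends the turn, subject to one last rule.

**Emptying.** If $x$ stops at $\beta$ in Step 2 or Step 5 and $\mu\in D_j(\beta)$, move it to the lexicographically least $\mu'\in S(\beta)$ with $\mu<_{1-j}\mu'$. Such a state exists by the definition of a board.

The construction is computable uniformly in $c$, whatever $f$ may be. Three facts follow from the rules and the definition of refinement.

**(M1)** If $x$ reaches $\alpha$, its $\alpha$-state at the end of that turn is in $S(\alpha)$. Indeed, any move in that turn is to a state in $S(\gamma)$ for some $\gamma\supseteq\alpha$.

**(M2)** If $x$ reaches $\beta$ in a state in $D_j(\beta)$ and stops there, it enters a new set $V_\gamma$ with $\gamma\subseteq\beta$. This includes stopping in Step 3, by the condition imposed on traps.

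**(M3)** Suppose that $x$ stops at $\beta$ in Step 2, and that its $\alpha'$-state is in $H_j(\alpha')$ for some child $\alpha'$ of $\beta$. Then its $\beta$-state is outside $D_j(\beta)$, so it is not moved. This applies in particular when $x$ stops because it is held.

## 5. Passing from a true node to its true child

A survivor $x$ is *regular at $\beta$* if it reaches $\beta$ at some stage and, at every stage $s$ after the first such stage, one of the following holds:

- $x$ reaches $\beta$;
- $s$ is not settled for $x$, and $x$ enters no set $V_\gamma$ at stage $s$.

Throughout this section, fix a side $j$, a true node $\beta$ and its true child $\alpha$. **Assume that almost all survivors of side $j$ are regular at $\beta$.** Note that once a ball has reached $\beta$, Step 4 never again applies to it for a node $\gamma\subseteq\beta$.

**Lemma 5 (Passage).** *Suppose that the gate function $\varphi_{q_j}$ of $\alpha$ is total. Then almost every survivor $x$ of side $j$ has the following properties.*

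*(a) It passes the gate of $\alpha$ at some stage.*

*(b) At every stage $s$ after its first passage, either it passes that gate again, or $s$ is not settled for $x$ and $x$ enters no set $V_\gamma$ at stage $s$.*

*(c) From the end of a turn in which it passes that gate until its next passage, it enters no set $V_\gamma$. During this time its states can therefore only increase in $\le_j$.*

*Proof.* Let $\alpha'$ be a left sibling of $\alpha$, visited $v$ times in total. If $v$ balls have received sound $(\alpha',\eta)$-claims by stage $t$, then no ball $x>t$ ever receives an $(\alpha',\eta)$-claim. Thus only finitely many balls carry sound claims from left siblings of $\alpha$.

Let $x$ be any other survivor that is regular at $\beta$ and satisfies Lemma 4 for $\alpha$. By (R), no left sibling of $\alpha$ holds $x$ at a settled stage. At all late stages, $x$ reaches $\beta$, its route extends $\alpha$, and the gate is open. This proves (a).

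After the first passage, the route always extends $\alpha$ and the gate stays open. So $x$ can fail to pass only by failing to reach $\beta$, or by being held by a left sibling of $\alpha$. Neither happens at a settled stage. In the first case $x$ enters no $V_\gamma$, by regularity. In the second it enters none, by (M3). This proves (b), and (c) follows. ∎

Let $n(\beta)=2e+i$, and let $B'$ refine $B(\beta)$. Suppose that a ball reaches $\beta$ in state $\mu$. Its *$B'$-pattern* is:

- $\mu$, if $B'$ has dimension $n(\beta)$;
- $\mu1$, if $B'$ has larger dimension and the ball is $\beta$-marked;
- $\mu0$, if $B'$ has larger dimension and the ball is not $\beta$-marked.

The pattern does not refer to any child of $\beta$. Until a ball first passes the gate of $\alpha$, its $B(\alpha)$-pattern equals its $\alpha$-state.

Put $E_j(B')=H_j(B')$, with one exception. If the dimension increases and $j=1-i$, let $E_j(B')$ consist of the members of $H_j(B')$ that end in 0.

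**Lemma 6 (Capture).** *Let $\eta\in E_j(B(\alpha))$, and take patterns with respect to $B(\alpha)$. Assume that on side $j$:*

*(i) almost every survivor has its pattern in $S(\alpha)$ whenever it reaches $\beta$;*

*(ii) infinitely many balls reach $\beta$ with pattern $\eta$ at a settled stage at which the gate of $\alpha$ is closed for them.*

*Then there are infinitely many survivors $x$ of side $j$ for which one of the following holds:*

- *the first passage of $x$ through the gate of $\alpha$ occurs at a settled stage, with pattern $\eta$;*
- *$x$ never passes that gate, and reaches $\beta$ with pattern $\eta$ at all late stages.*

*Proof.* We first show that infinitely many balls receive sound $(\alpha,\eta)$-claims. Suppose that exactly $r$ do. Choose $x$ as in (ii), different from these $r$ balls, and so large that $v(\alpha,x)>r$. At the stage given by (ii), at most $r$ smaller balls carry live $(\alpha,\eta)$-claims, by (R). So Step 1 gives $x$ a sound claim, a contradiction.

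Now let $x$ receive a sound $(\alpha,\eta)$-claim at stage $s$. Discarding finitely many balls, assume that $x$ is regular at $\beta$ and satisfies (i) and Lemma 4. At stage $s$ the gate is closed, so $x$ has not yet passed it, and its pattern is $\eta$. Every stage $t\ge s$ is settled for $x$, so $x$ reaches $\beta$ at every such stage.

Suppose that $x$ has pattern $\eta$ at stage $t\ge s$, and has not passed the gate of $\alpha$ by the end of stage $t$. If its route goes through $\alpha$, it stops in Step 2. Otherwise its route goes through a right sibling of $\alpha$. Then it again stops in Step 2, because $\alpha$ holds it. In both cases it is not moved, by (M3).

Its pattern $\eta'$ at stage $t+1$ therefore satisfies $\eta\le_j\eta'$. By (i), $\eta'\in S(\alpha)$. Since $\eta$ is $\le_j$-maximal in $S(\alpha)$, we get $\eta'=\eta$. The lemma follows by induction on $t$. ∎

## 6. Choosing the instructions

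We describe how $\emptyset''$, given $c$ and a node $\beta$, chooses an instruction. All questions concern the completed construction with parameter $c$.

Write $B=B(\beta)=(n,S,D_0,D_1)$ and $n=2e+i$. Define two subsets of $S$.

- $T=T(\beta)$ is the set of $\nu$ such that infinitely many survivors of side $i$, at some stage, reach $\beta$ in state $\nu$ while $\beta$-marked.
- $G=G(\beta)$ is defined in the same way, except that the stage must be settled for the ball.

Thus $G\subseteq T$. Membership in either set is $\Pi^0_2(A_i)$, so $\emptyset''$ computes both.

Use the first case that applies, taking least witnesses.

**Case 1.** There are $\nu\in S\setminus(D_0\cup D_1)$ and a side $j$ such that no survivor $x>n$ of side $j$ has final $\beta$-state $\nu$. (This condition is $\Pi^0_2$.)

- **1a.** If $\nu$ is not $\le_j$-maximal in $S$, obtain $B'$ from $B$ by adding $\nu$ to $D_{1-j}$. Use no trap.
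- **1b.** Otherwise let $B'=B$, use no trap, and take both gate indices to be indices of the nowhere defined function.

**Case 2.** There are $\nu\in T$ and $\nu'\in S$ with $\nu\le_{1-i}\nu'$, such that no $\mu\in T$ satisfies $\nu'\le_i\mu$. Necessarily $\nu'\ne\nu$. Let $B'=B$ and use the trap $(\nu,\nu')$.

**Case 3.** Some $\nu\notin D_i$ is a $\le_i$-maximal member of $T$, and either $\nu\notin G$ or $\nu\in D_{1-i}$. Let $B'=B$ and use the trap $(\nu,\nu)$.

**Case 4.** None of the above holds. Use no trap, and define $B'$, of dimension $n+1$, by
$$
\begin{aligned}
T^+&=\{\nu'\in S:\exists\nu\in T\ (\nu\le_{1-i}\nu')\},\\
S'&=\{\nu0:\nu\in S\}\cup\{\nu1:\nu\in T^+\},\\
D'_j&=\{\eta\in S':\eta\restriction n\in D_j\}\qquad(j=0,1).
\end{aligned}
$$

**Gates.** Except in Case 1b, choose each $q_j$ by the search of Lemma 3, applied to the sets
$$P_{j,\eta}=\{(x,s): s\text{ is settled for }x,\text{ and $x$ reaches $\beta$ at $s$ with $B'$-pattern }\eta\}$$
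for $\eta\in E_j(B')$. Here $x$ ranges over balls of side $j$. These sets are uniformly $A_j$-computable.

**The fixed point.** Let $F(c,m)$ be the result of finding the true node of length $m$ for parameter $c$, and applying this procedure to it. The value is undefined if there is no such node or if a search fails. Then $F$ is partial $\emptyset''$-computable. By the relativized recursion theorem, fix $c$ such that the function $f$ with index $c$ is $F(c,\cdot)$.

From now on there is a single construction. If the procedure returns an instruction at a true node, then that node has a true child carrying that instruction. We do not assume that $f$ is total. This will be proved.

We first record the finite combinatorics of Case 4.

**Lemma 7.** *In Case 4, $B'$ is a board refining $B$, and*
$$
\begin{aligned}
H_{1-i}(B')&=\{\nu0:\nu\in H_{1-i}(B)\}\cup\{\nu1:\nu\in H_{1-i}(B)\cap T^+\},\\
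H_i(B')&\subseteq\{\nu0:\nu\in H_i(B)\setminus T\}\cup\{\nu1:\nu\in G\}.
\end{aligned}
$$

*Proof.* We claim:

$(\dagger)$ If $\nu$ is $\le_i$-maximal in $T^+$ and $\nu\notin D_i$, then $\nu\in G\setminus D_{1-i}$.

Since Case 2 fails, $\nu\le_i\mu$ for some $\mu\in T\subseteq T^+$. So $\nu=\mu$, and $\nu$ is a $\le_i$-maximal member of $T$. The failure of Case 3 now gives $(\dagger)$.

The new coordinate belongs to side $i$, and $T^+$ is upward closed in $S$ under $\le_{1-i}$. Hence a state $\nu b\in S'$ is $\le_{1-i}$-maximal in $S'$ iff $\nu$ is $\le_{1-i}$-maximal in $S$. This gives the formula for $H_{1-i}(B')$ and the board condition for $D'_i$.

If $\nu0$ is $\le_i$-maximal in $S'$, then $\nu$ is $\le_i$-maximal in $S$ and $\nu\notin T^+$. In particular, $\nu\notin D_{1-i}$.

If $\nu1$ is $\le_i$-maximal in $S'$, then $\nu$ is $\le_i$-maximal in $T^+$. Either $\nu\in D_i$ or $(\dagger)$ applies, and in both cases $\nu\notin D_{1-i}$.

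These two observations give the board condition for $D'_{1-i}$. Together with $(\dagger)$, they give the inclusion for $H_i(B')$. Disjointness and refinement are immediate. ∎

## 7. The invariant

Let $\nu$ be a state of length $n(\beta)$. On a given side, we say that:

- $\nu$ is *inhabited at $\beta$* if infinitely many survivors have final $\beta$-state $\nu$;
- $\nu$ is *supplied at $\beta$* if infinitely many balls reach $\beta$ in state $\nu$ at a settled stage.

A true node $\beta$ is *good* if, for both sides $j$:

**(G1)** Almost all survivors of side $j$ are regular at $\beta$.

**(G2)** Every state in $H_j(\beta)$ is supplied at $\beta$ on side $j$.

**(G3)** No state in $D_{1-j}(\beta)$ is inhabited at $\beta$ on side $j$.

The root is good. Indeed, each side has infinitely many survivors, and a survivor $x$ reaches the root at every stage $s\ge x$.

**Proposition 8.** *If $\beta$ is good, then Case 1b does not occur at $\beta$, and $\beta$ has a true child, which is good.*

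*Proof.* Keep the notation of Section 6. Since $S$ is finite, the definition of $T$ gives:

$(*)$ Almost every survivor of side $i$ has its state in $T$ whenever it reaches $\beta$ while $\beta$-marked.

It follows that hypothesis (i) of Lemma 6 holds for the board $B'$, on both sides and in every case.

**Case 1b does not occur.** Suppose that it does, with witnesses $\nu$ and $j$. The procedure returns an instruction, so $\beta$ has a true child $\alpha$ whose gate never opens. We have $\nu\in H_j(\beta)=H_j(\alpha)$. Hypothesis (ii) of Lemma 6 follows from (G2).

No ball passes the gate of $\alpha$. So Lemma 6 gives infinitely many survivors of side $j$ with final $\beta$-state $\nu$. This contradicts the condition of Case 1.

**The true child exists.** We check that each $P_{j,\eta}$ has infinitely many first coordinates. In Cases 1a, 2 and 3, this follows from (G2), because $H_j(B')\subseteq H_j(B)$. In Case 4, Lemma 7 leaves three possibilities.

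- $j=1-i$ and $\eta=\nu0$ with $\nu\in H_j(B)$. Use (G2).
- $j=i$ and $\eta=\nu0$ with $\nu\in H_i(B)\setminus T$. Use (G2) and $(*)$.
- $j=i$ and $\eta=\nu1$ with $\nu\in G$. Use the definition of $G$.

Thus both searches terminate, and $\beta$ has a true child $\alpha$ with board $B'$. Its gate functions are total. By their choice, hypothesis (ii) of Lemma 6 holds for both $j$ and every $\eta\in E_j(B')$.

**(G1) holds at $\alpha$.** By Lemma 5(a,b), it suffices to prove:

$(**)$ Almost every survivor reaches $\alpha$ whenever it passes the gate of $\alpha$.

We consider only survivors that satisfy Lemma 5 and, on side $i$, $(*)$. In Cases 1a, 2 and 3 we have $S'=S$, so Step 5 stops no ball. In these cases it is enough to show that $\alpha$ traps only finitely many survivors. Only balls of side $i$ can be trapped, and Case 1a has no trap.

*Case 2.* Suppose that $x$ is trapped, and so moved to $\nu'$. By Lemma 5, it passes the gate again, in a $\beta$-state $\mu\ge_i\nu'$. It is still $\beta$-marked, so $\mu\in T$ by $(*)$. This contradicts the choice of $\nu'$.

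*Case 3.* Suppose that $x$ is trapped. It stays in state $\nu$ for that turn. At its next passage its state is some $\mu\ge_i\nu$, and $\mu\in T$ by $(*)$. By maximality $\mu=\nu$, so $x$ is trapped again.

By induction and Lemma 5(b), $x$ reaches $\beta$, marked and in state $\nu$, at all late stages. If this happened for infinitely many $x$, then $\nu$ would belong to $G$ and be inhabited on side $i$. By (G3), the latter implies $\nu\notin D_{1-i}$. This contradicts the condition of Case 3.

*Case 4.* There is no trap. On side $i$, the $\alpha$-state of a ball equals its pattern, which lies in $S'$ by $(*)$.

On side $1-i$, argue by induction over the passages of $x$. At the first passage, Step 4 gives it a state in $S'$. Suppose that it reaches $\alpha$ at some passage. By (M1), it ends that turn in a state $\nu b\in S'$. By Lemma 5(c), its state at the next passage is $\mu b$ with $\nu\le_{1-i}\mu$. Also $\mu\in S$, since $x$ has just reached $\beta$. If $b=0$, then $\mu b\in S'$. If $b=1$, then $\nu\in T^+$, so $\mu\in T^+$ and again $\mu b\in S'$. Thus $x$ reaches $\alpha$.

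This proves $(**)$.

**(G2) holds at $\alpha$.** Let $\eta\in E_j(B')$. By Lemmas 5 and 6 and $(**)$, infinitely many balls of side $j$ first pass the gate of $\alpha$ at a settled stage, with pattern $\eta$, and reach $\alpha$ at that stage. Unless we are in Case 4 with $j=1-i$, they reach $\alpha$ in state $\eta$, and $E_j(B')=H_j(B')$. This gives (G2).

In the remaining case, fix $\nu\in H_{1-i}(B)$. The balls just obtained for $\eta=\nu0$ receive sound $(\alpha,\nu0)$-entries or sound $(\alpha,\nu1)$-entries. A ball receiving such an entry reaches $\alpha$ in the recorded state at a settled stage. If $\nu\notin T^+$, all these entries are for $\nu0$, which is all that Lemma 7 requires.

If $\nu\in T^+$, we must show that both kinds occur infinitely often. Suppose that only $r$ balls receive sound $(\alpha,\nu b)$-entries. Then infinitely many receive sound entries of the other kind. Choose one of our balls $x$, different from the $r$ balls, so large that more than $r$ balls received sound entries of the other kind before stage $x$.

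Consider Step 4 for $x$ at $\alpha$. By (R), the count for $\nu b$ is at most $r$, while the other count exceeds $r$. So $x$ receives a sound $(\alpha,\nu b)$-entry, a contradiction.

**(G3) holds at $\alpha$.** The state added to $D_{1-j}$ in Case 1a is not inhabited on side $j$, by the condition of that case. For either side $j$, every other member of $D_{1-j}(\alpha)$ equals or extends a member of $D_{1-j}(\beta)$. So (G3) is inherited from $\beta$. ∎

Thus $f$ is total, and the true nodes form an infinite $\emptyset''$-computable path of good nodes.

**Lemma 9.** *Case 4 occurs infinitely often on the true path.*

*Proof.* Consider a stretch of the true path on which the dimension is a fixed $n$. Each occurrence of Case 1a enlarges $D_0\cup D_1$, so there are at most $2^n$ of them.

Let $\alpha$ be the child of $\beta$ within this stretch. A ball that reaches $\alpha$ has just reached $\beta$ in the same state, with the same marking. So $T(\alpha)\subseteq T(\beta)$. If $\alpha$ has a trap $(\nu,\nu')$, then no marked ball reaches $\alpha$ in state $\nu$. Hence $\nu\in T(\beta)\setminus T(\alpha)$. Cases 2 and 3 therefore occur at most $2^n$ times in total, and the stretch is finite. ∎

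## 8. The isomorphism

By Lemma 9, every coordinate $k=2e+i$ is introduced by a unique true node $\alpha$. Define
$$U^i_k=W_e,\qquad U^{1-i}_k=V_\alpha .$$
For each $j$, the sequence $(U^j_k)_{k\in\omega}$ consists of c.e. sets, includes every c.e. set, and has a $\emptyset''$-computable sequence of indices.

For a state $\sigma$, put
$$C^j_\sigma=\{x\notin A_j:\ \forall k<|\sigma|\ (x\in U^j_k\iff\sigma(k)=1)\}.$$
If $\beta$ is true and $n(\beta)=|\sigma|$, this is the set of survivors of side $j$ with final $\beta$-state $\sigma$.

**Lemma 10.** *Let $\beta$ be true, with board $(n,S,D_0,D_1)$. If $|\nu|=n$ and $C^j_\nu$ is infinite for some $j$, then $\nu\in S\setminus(D_0\cup D_1)$.*

*Proof.* By (G3), $\nu\notin D_{1-j}$. By (G1), some $x\in C^j_\nu$ is regular at $\beta$. It reaches $\beta$ in state $\nu$ at all late stages, so $\nu\in S$.

Suppose that $\nu\in D_j$. At each late stage, $x$ stops at a node $\gamma\supseteq\beta$ on its final route. It reaches $\gamma$ in a state of $S(\gamma)$ extending $\nu$. By refinement, this state lies in $D_j(\gamma)$. By (M2), $x$ therefore enters a new set built by a node on its final route at every late stage. There are only finitely many such sets, a contradiction. ∎

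**Lemma 11.** *For every state $\sigma$, the set $C^0_\sigma$ is finite iff $C^1_\sigma$ is finite.*

*Proof.* Suppose that $C^j_\sigma$ is finite. By Lemma 9, choose a true node $\beta$ at which Case 4 occurs, such that $n=n(\beta)$ is at least $|\sigma|$ and bounds $C^j_\sigma$.

Case 1 fails at $\beta$. So no member of $S(\beta)\setminus(D_0(\beta)\cup D_1(\beta))$ extends $\sigma$. By Lemma 10, $C^{1-j}_\nu$ is finite for every $\nu\supseteq\sigma$ of length $n$. The union of these sets is $C^{1-j}_\sigma$. ∎

**Proof of Theorem 1.** Let $n>k,l$. We have $U^j_k\cup A_j\subseteq^*U^j_l\cup A_j$ iff $C^j_\sigma$ is finite for every $\sigma$ of length $n$ with $\sigma(k)=1$ and $\sigma(l)=0$. By Lemma 11, this condition does not depend on $j$. Hence
$$(U^0_k\cup A_0)^*\longmapsto(U^1_k\cup A_1)^*$$
is well defined, and it preserves and reflects order. Both sequences include all c.e. sets, so it is an isomorphism $\mathcal L^*(A_0)\to\mathcal L^*(A_1)$. Since $W_e=U^0_{2e}=U^1_{2e+1}$, both directions are $\emptyset''$-computable on indices.

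We obtain a bijection $\pi:\overline{A_0}\to\overline{A_1}$ by the standard back-and-forth argument (compare [13, Chapter XV]). At step $t$, take the least unmatched survivor $x$ of side $j=t\bmod2$. Take the longest $\sigma$ with $|\sigma|\le t$ such that $x\in C^j_\sigma$ and $C^j_\sigma$ is infinite. The empty string always qualifies. Match $x$ with an unmatched member of $C^{1-j}_\sigma$, which exists by Lemma 11.

For each $k$, only finitely many survivors lie in finite sets $C^j_\sigma$ with $|\sigma|=k+1$. So almost all matched pairs agree on coordinate $k$. That is,
$$\pi(U^0_k\setminus A_0)=^*U^1_k\setminus A_1 .$$
Finite variants of c.e. sets are c.e. Hence, for $X\subseteq\overline{A_0}$, the set $A_0\cup X$ is c.e. iff $A_1\cup\pi(X)$ is c.e. Taking $A_0=A$ and $A_1=\emptyset$ completes the proof. ∎

## 9. Optimality

By Corollary 2, the low₂ degrees cannot be replaced in Theorem 1 by any larger class of c.e. degrees. The complexity of the isomorphism is also best possible.

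**Proposition 12.** *Every c.e. degree that is low₂ but not low contains a coinfinite c.e. set $A$ such that $\mathcal L^*(A)$ is $\Delta^0_3$-isomorphic, but not $\Delta^0_2$-isomorphic, to $\mathcal E^*$.*

*Proof.* By [5], every nonlow c.e. degree contains a c.e. set $A$ for which $\{e:W_e\subseteq^*A\}$ is not $\Sigma^0_2$. Such an $A$ is coinfinite, so Theorem 1 gives a $\Delta^0_3$ isomorphism.

Suppose that some $g\le_T\emptyset'$ presents an isomorphism $(W_e\cup A)^*\mapsto W_{g(e)}^*$. Then $W_e\subseteq^*A$ iff $W_{g(e)}$ is finite. This condition is $\Sigma^0_1(\emptyset')$, and hence $\Sigma^0_2$, a contradiction. ∎
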